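# A uniform probabilistic Tits alternative with optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aoun proved that independent random walks on a finitely generated, non virtually solvable linear group generate a free group with exponentially high probability. His theorem assumes exponential moments, and its rate depends on the walks in an unspecified way. We remove the moment assumption and make the rate uniform. In particular, for the simple random walk on any finite symmetric generating set $S\subset \mathrm{GL}_d(K)$, the probability that $k$ walks of length $n$ fail to generate freely is at most $15k^2e^{-cn/|S|}$, where $c>0$ depends only on $d$. The dependence on $|S|$ is optimal.

## 1. Introduction

All probability measures are discrete. A tuple $(M_1,\dots,M_k)$ is *free* if it freely generates a free group.

### Previous results

Let $\Gamma\subset\mathrm{GL}_d(K)$ be finitely generated and not virtually solvable. Let $\mu,\mu'$ have exponential moments and supports generating $\Gamma$ as a semigroup. Answering a question of Guivarc'h [Gu], Aoun [A1] proved that the associated independent walks satisfy
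$$\limsup_{n\to\infty}\tfrac1n\log\mathbb P\big((M_n,M_n')\text{ is not free}\big)<0 .$$
He later removed finite generation for Zariski-dense subgroups of real semisimple groups without compact factors, still assuming exponential moments [A2]. Aoun and Sert [AS] gave explicit bounds for discrete groups acting on hyperbolic spaces, including discrete subgroups of rank one groups.

Gouëzel's pivoting method [Go] gives exponential estimates without moments on hyperbolic spaces. Choi [C] applied it to free groups of circle homeomorphisms. Péneau [P] used it to prove moment-free contraction estimates for a strongly irreducible proximal measure over a local field.

Two related results are uniform over all fields and generating sets. Breuillard's strong Tits alternative [B2] produces one free pair of word length bounded in terms of $d$. Becker and Breuillard [BB] prove that random walks on semisimple groups escape proper subvarieties at a uniform exponential rate. Neither result says that random pairs are free: the non-free pairs form a countable union of subvarieties of unbounded degree.

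### New results

In Theorems A and B, $K$ is any field, $S\subset\mathrm{GL}_d(K)$ is a finite symmetric set generating a group that is not virtually solvable, and $G$ is the Zariski closure of $\langle S\rangle$. The constants $c>0$ and $N$ **depend only on $d$**, and the bounds hold for all $n,k\ge1$.

**Theorem A.** *Let $\mu$ be a symmetric probability measure on $G$ with $\mu(s)\ge\alpha>0$ for all $s\in S$. If $M_1,\dots,M_k$ are independent with law $\mu^{*n}$, then*
$$\mathbb P\big((M_1,\dots,M_k)\text{ is not free}\big)\le 15k^2e^{-c\alpha n}.$$

No moment is assumed. By Borel–Cantelli, $\lfloor e^{c\alpha n/3}\rfloor$ walks are almost surely free for all large $n$.

The exponent is optimal up to the value of $c$. Take a free pair $a,b\in\mathrm{SL}_2(\mathbb Z)$ and the uniform measure on $S=\{a^{\pm1},\dots,a^{\pm m},b^{\pm1}\}$, so that $\alpha=1/|S|$. Two walks both stay in $\langle a\rangle$ with probability $(1-2\alpha)^{2n}\ge e^{-8\alpha n}$.

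At the cost of a power of $\alpha$, the steps need be neither symmetric nor identically distributed.

**Theorem B.** *Let $X_{i,t}$ be independent $G$-valued random variables with $\mathbb P(X_{i,t}=s)\ge\alpha>0$ for all $s\in S$. Put $M_i=X_{i,1}\cdots X_{i,n}$. Then $(M_1,\dots,M_k)$ fails to be free with probability at most $15k^2e^{-c\alpha^Nn}$.*

Finally, Aoun's theorem holds without moments and without finite generation.

**Theorem C.** *Let $\Gamma\subset \mathrm{GL}_d(K)$ be a countable group with a finitely generated subgroup that is not virtually solvable. Let $\mu,\mu'$ be probability measures whose supports each generate $\Gamma$ as a semigroup. There is $c'>0$ such that $k$ independent walks of length $n$, each driven by $\mu$ or $\mu'$, fail to be free with probability at most $15k^2e^{-c'n}$.*

To my knowledge, a rate uniform over fields and generating sets is new even for simple random walks on two-generator subgroups of $\mathrm{SL}_2(\mathbb C)$. The proof uses an ultraproduct, so it gives no numerical values for $c$ and $N$.

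### Sources of the method

The one deep input is Breuillard's height gap theorem [B1], quoted in §4. Selecting a place by the product formula is an idea from [B2] and [BB]. Section 2 is a variant of Gouëzel's pivoting, proved by counting non-crossing matchings. The construction of simultaneous gaps in §6 follows ideas of [MS] and [AMS].

The linear rate requires control of products in which the letters of $S$ are separated by arbitrary matrices. Section 5 supplies this control. Standard facts on algebraic groups and highest weights can be found in [J].

## 2. Ping-pong in the presence of arbitrary factors

Let a group $G$ act on a set $X$. A *marked element* is an element $y\in G$ together with four subsets $A(y^{\pm1}),B(y^{\pm1})$ of $X$ such that
$$yB(y)\subsetneq A(y),\qquad y^{-1}B(y^{-1})\subsetneq A(y^{-1}).$$
The inverse of a marked element is thus marked. A group element may carry several markings.

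An *$\varepsilon$-Schottky family* is a set $\mathcal F$ of finitely supported laws on marked elements, closed under inversion, with the following property. If $y,y'$ are independent with laws in $\mathcal F$, then
$$\mathbb P\big(wA(y')\not\subset B(y)\big)\le\varepsilon\qquad\text{for every }w\in G.$$

Put $\varepsilon_0=2^{-20}$ and fix an $\varepsilon_0$-Schottky family $\mathcal F$. A *chain* is a product $w_0y_1w_1\cdots y_{2m}w_{2m}$, where the $w_t\in G$ are fixed and the $y_t$ are independent with laws in $\mathcal F$.

For $a<b$, let $w_{ab}$ be the subproduct strictly between $y_a$ and $y_b$. Call $(a,b)$ *linked* if $w_{ab}A(y_b)\subset B(y_a)$. Linking is transitive, since $w_{ac}=w_{ab}y_bw_{bc}$ and $y_bB(y_b)\subset A(y_b)$.

**Lemma 2.1.** *With probability at least $1-e^{-m}$, one can delete fewer than $m/2$ indices of a chain so that all pairs of surviving indices are linked.*

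*Proof.* Start with the list $1,\dots,2m$. As long as two neighbours in the current list are not linked, delete both. Only the list changes; the products $w_{ab}$ do not. By transitivity, all pairs in the final list are linked.

The deleted pairs form a non-crossing matching. There are at most $3^{2m}$ such matchings, since each is determined by its sets of left and right endpoints.

Fix a non-crossing matching with $u=\lceil m/4\rceil$ pairs, and order its pairs $(a,b)$ by increasing $b-a$. Neither endpoint of a pair lies in the interval spanned by an earlier pair. Conditioning on all $y_t$ with $t\ne a,b$ therefore determines both $w_{ab}$ and the status of every earlier pair. Under this conditioning, $(a,b)$ is unlinked with probability at most $\varepsilon_0$.

So all $u$ pairs are unlinked with probability at most $\varepsilon_0^u$. The probability that at least $u$ pairs are deleted is thus at most $3^{2m}\varepsilon_0^{m/4}=(9/32)^m\le e^{-m}$. ∎

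**Proposition 2.2.** *If $M_1,\dots,M_k$ are independent chains with $2m$ marked elements each, they fail to be free with probability at most $4k^2e^{-m}$.*

*Proof.* Each of the $2k$ formal letters $M_i^{\pm1}$ is a chain. Let $x,x'$ be letters with $x'\ne x^{-1}$. The right half of $x$ and the left half of $x'$ involve disjoint sets of random variables, so together they form a chain, which we call a junction.

There are $4k^2$ letters and junctions in all. Suppose the conclusion of Lemma 2.1 holds for each of them.

Consider a nonempty cyclically reduced word, read cyclically. Each half of each letter has $m$ indices. Fewer than $m/2$ of them are deleted in the letter, and fewer than $m/2$ in the junction containing that half. In each half, choose an index that survives in both.

Cyclically consecutive chosen indices are then linked. Hence the word is conjugate to a product $z_1v_1\cdots z_rv_r$ with marked $z_i$ and $v_iA(z_{i+1})\subset B(z_i)$, indices taken modulo $r$. This product maps $A(z_1)$ into $z_1B(z_1)\subsetneq A(z_1)$, so it is not the identity. ∎

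We apply the proposition as follows. Suppose a random element of $G$ has law at least $\theta\pi$, where $\pi\in\mathcal F$ is viewed as a law on $G$. We can sample it by first tossing a coin: with probability $\theta$ it is *active*, and is drawn from $\pi$.

Suppose now that each $M_i$ contains $b$ disjoint blocks, which are active independently with probability at least $\theta$. Suppose also that, given all data other than the values of the active blocks, these values are independent with laws in $\mathcal F$. By Chernoff's inequality, $M_i$ has fewer than $\theta b/2$ active blocks with probability at most $e^{-\theta b/8}$. Freezing surplus blocks and taking $m=\lfloor\theta b/4\rfloor$ gives
$$\mathbb P(\text{not free})\le ke^{-\theta b/8}+4k^2e^{1-\theta b/4}\le12k^2e^{-\theta b/8}.\tag{1}$$

## 3. The key proposition, and deduction of the theorems

A *model group* is a group scheme $\mathcal G=\mathcal L\rtimes F$ over $\mathbb Z$, where:

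- $\mathcal L$ is a nontrivial pinned semisimple Chevalley group of adjoint type;
- $F$ is a group of diagram automorphisms that is transitive on the simple factors of $\mathcal L$.

There are finitely many model groups of each rank. For each, fix a closed embedding over $\mathbb Z$ in a general linear group.

**Lemma 3.1.** *Let $K$ be algebraically closed, and let $H\trianglelefteq G\le\mathrm{GL}_d(K)$ with $H$ closed, connected and non-solvable. There are a model group of rank at most $d$ and a surjective homomorphism $\varphi:G\to\mathcal G(K)$ that restricts to a surjective morphism $H\to\mathcal L(K)$.*

*Proof.* The group $G$ acts by conjugation on the adjoint quotient of $H/\mathrm{Rad}(H)$, permuting its simple factors. Let $\mathcal L(K)$ be the product of the factors in one orbit. Its group of algebraic automorphisms is the semidirect product of $\mathcal L(K)$ with the diagram automorphisms, and $H$ maps onto the inner automorphisms. So the image of $G$ has the required form. ∎

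**Proposition 3.2.** *For every model group $\mathcal G$ and every $\varepsilon>0$ there is $N$ with the following property. Let $K$ be a countable algebraically closed field, and let $S\subset\mathcal G(K)$ be a finite symmetric set generating a Zariski-dense subgroup. Then $S$ has a nonempty symmetric subset $\Sigma$ for which the following holds.*

*Let $\lambda$ be any symmetric probability measure on $\mathcal G(K)$ with $\lambda(\mathcal L(K))\ge1/(2|F|)$. Let the $g_i$ have law $\lambda$ and the $x_i$ be uniform on $\Sigma$, all independent. There are $1\le j\le N$ and an $\varepsilon$-Schottky family $\mathcal F$, for some action of $\mathcal G(K)$, such that with probability at least $1/N$ the conditional law of*
$$g_0x_1g_1\cdots x_jg_j\tag{2}$$
*given $g_0,\dots,g_j$ is at least $\pi/N$ for some $\pi\in\mathcal F$. The law $\pi$ may depend on the $g_i$.*

The proof occupies §§4–6. We will twice use the following consequence of Cauchy–Schwarz: for a symmetric probability measure $\psi$ on $F$,
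$$\psi^{*2t}(1)=\sum_{\sigma\in F}\psi^{*t}(\sigma)^2\ge1/|F|.\tag{3}$$

Each theorem involves only countably many matrices, so we may assume that $K$ is countable and algebraically closed.

A tuple with a free homomorphic image is free. For Theorems A and B, Lemma 3.1 with $H=G^0$ therefore lets us assume that $G=\mathcal G(K)$. Choose one $N$ that satisfies Proposition 3.2 for $\varepsilon_0$ and all model groups of rank at most $d$. Put
$$c=\frac1{16N^2(N+1)},$$
and let $U$ be the uniform measure on $\Sigma$.

**Proof of Theorem A.** Write $\mu=\alpha U+(1-\alpha)\nu$, with $\nu$ a symmetric probability measure. Generate each step by tossing a coin with success probability $\alpha$, and then drawing from $U$ or from $\nu$ accordingly.

Grouping consecutive $\nu$-steps writes the infinite sequence of steps as $g_0x_1g_1x_2\cdots$. The $x_i$ have law $U$ and are independent of each other, of the coins and of the $\nu$-steps. The $g_i$ are independent with the symmetric law
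$$\lambda=\sum_{t\ge0}\alpha(1-\alpha)^t\nu^{*t}.$$
The even terms have total mass at least $1/2$, so $\lambda(\mathcal L(K))\ge1/(2|F|)$ by (3). Apply Proposition 3.2 to $\lambda$.

Cut the sequence into blocks of the form (2), separated by single letters $x_i$. Consider the first $b=\lfloor\alpha n/(2N+2)\rfloor$ blocks of each walk. Given the coins and the $\nu$-steps, the blocks and the separators are independent.

If the $g_i$ of a block satisfy the conclusion of the proposition, activate the block with probability $1/N$. Different blocks involve different $g_i$, so blocks are active independently, with probability at least $N^{-2}$.

Outside an event of probability at most $ke^{-\alpha n/8}$, determined by the coins, every walk has at least $\alpha n/2$ successes by time $n$. In that case its first $b$ blocks are factors of $M_i$, and the argument for (1) applies. The failure probability is therefore at most
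$$ke^{-\alpha n/8}+12k^2e^{-b/(8N^2)}\le15k^2e^{-c\alpha n}.\qquad∎$$

**Proof of Theorem B.** Proposition 3.2 with $\lambda=\delta_1$ gives $U^{*j}\ge\pi/N$. Every step has law at least $\alpha U$, so any $j$ consecutive steps have a product with law at least $\alpha^N\pi/N$. Apply (1) with $\theta=\alpha^N/N$ and $b=\lfloor n/N\rfloor$. ∎

**Proof of Theorem C.** Among finite symmetric sets $S\subset\Gamma$ with $\langle S\rangle$ not virtually solvable, choose one maximizing the dimension of the Zariski closure of $\langle S\rangle$. The identity component $H$ of this closure does not change when $S$ is enlarged, so $\Gamma$ normalizes $H$.

Apply Lemma 3.1 to $\Gamma H$, and enlarge $S$ so that its image generates $F$. Passing to images, we may assume that $\Gamma\subset\mathcal G(K)$ and that $\langle S\rangle$ is Zariski dense.

Choose $q\ge1$ with $\mu^{*q}(1)>0$ and $\mu'^{*q}(1)>0$. Proposition 3.2, with $\varepsilon=\varepsilon_0/q^2$ and $\lambda=\delta_1$, gives a law $\pi\in\mathcal F$ carried by $\Gamma$. For each $y$ in its support, choose $t(y)\ge1$ with $\mu^{*t(y)}(y)>0$.

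Let $\pi_\mu$ be $\pi$ conditioned on a most likely residue of $t(y)$ modulo $q$. Then $\pi_\mu\le q\pi$. Padding with loops of length $q$ shows that $\mu^{*t}\ge\theta\pi_\mu$ for some $t\ge1$ and $\theta>0$. Define $\pi_{\mu'}$ in the same way. These two laws and their inverses form an $\varepsilon_0$-Schottky family, and (1) finishes the proof. ∎

## 4. Choosing an absolute value

### 4.1. Heights

We use the following form of the height gap theorem.

**Theorem** (Breuillard [B1, Corollary 1.7]). *For every $D$ there are $N_1$ and $\delta>0$ with the following property. If a finite set $S\subset\mathrm{GL}_D(\overline{\mathbb Q})$ contains $1$ and generates a group that is not virtually solvable, then some element of $S^{N_1}$ has an eigenvalue of absolute logarithmic Weil height greater than $\delta$.*

Call an element of a field *$\delta$-large* if it is transcendental over the prime field, or is an algebraic number of height at least $\delta$.

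**Lemma 4.1.** *Let $K$ be algebraically closed, and let $S\subset\mathrm{GL}_D(K)$ be finite and symmetric, with $1\in S$.*

*(a) If $\langle S\rangle$ is irreducible and the traces of $S^{2D^2+1}$ lie in an algebraically closed subfield $E$, then $\langle S\rangle$ is conjugate into $\mathrm{GL}_D(E)$.*

*(b) If $\langle S\rangle$ is not virtually solvable, then some element of $S^{N_2}$ has a $\delta$-large eigenvalue. Here $N_2$ and $\delta>0$ depend only on $D$.*

*Proof.* (a) By Burnside's theorem, $S^{D^2}$ contains a basis $b_1=1,b_2,\dots$ of $M_D(K)$. The trace form is nondegenerate, so each $sb_i$ with $s\in S$ has coordinates in $E$. The $E$-span of the $b_i$ therefore contains $\langle S\rangle$, and is an $E$-form of the algebra $M_D(K)$. It is isomorphic to $M_D(E)$, and the Skolem–Noether theorem gives the conjugation.

(b) The image of $\langle S\rangle$ on some composition factor of $K^D$ is not virtually solvable. If no element of $S^{2D^2+1}$ has a transcendental eigenvalue, (a) realizes this image over the algebraic closure of the prime field. In positive characteristic the image would then be finite, which is impossible. In characteristic zero, apply Breuillard's theorem. ∎

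The next lemma finds a single place at which no nonzero polynomial expression is too small.

**Lemma 4.2.** *Given $r$ and $\delta>0$, there are numbers $b_P>0$, indexed by $P\in\mathbb Z[Z_1,\dots,Z_r]$, with the following property. Let $K$ be a countable field, and let $z\in K^r$ with $z_1$ $\delta$-large. Then $K$ has an absolute value such that*
$$\max_i|z_i|=e^{\delta/2},\qquad |P(z)|\ge b_P\ \text{ whenever }P(z)\ne0.$$
*It is either ultrametric, or of the form $|\tau(\cdot)|^\theta$ with $\tau:K\hookrightarrow\mathbb C$ and $0<\theta\le1$.*

*Proof.* Let $K'$ be the field generated by the $z_i$.

If $K'$ is a number field, use its standard absolute values with weights $n_v=[K'_v:\mathbb Q_v]/[K':\mathbb Q]$. The archimedean weights sum to $1$.

Otherwise, choose a transcendence basis $t_1,\dots,t_m$ among the $z_i$. View $K'$ as a function field in one variable over the field generated by $t_2,\dots,t_m$, and weight its places by their degrees $n_v$.

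In both cases the product formula holds. Put $\eta_v=\log^+\max_i|z_i|_v$ and $\eta=\sum_vn_v\eta_v$. Then $\eta>0$, and $\eta\ge\delta$ in the number field case. If $P(z)\ne0$, then
$$\sum_vn_v\log^+|P(z)|_v^{-1}=\sum_vn_v\log^+|P(z)|_v\le A_P\,\eta,$$
where $A_P=1+\deg P+\delta^{-1}\log\|P\|_1$ and $\|P\|_1$ is the sum of the moduli of the coefficients.

Enumerate the nonzero polynomials as $P_1,P_2,\dots$, and set
$$\Psi_v=\sum_{j:\,P_j(z)\ne0}2^{-j}A_{P_j}^{-1}\log^+|P_j(z)|_v^{-1}.$$
Then $\sum_v n_v\Psi_v\le\eta$.

Discard the places with $\eta_v=0$ and the archimedean places with $\eta_v<\delta/2$. The remaining places contribute at least $\eta/2$ to $\eta$, so one of them satisfies $\Psi_v\le2\eta_v$. Raise its absolute value to the power $\theta=\delta/(2\eta_v)$ and extend it to $K$. The conclusion holds with $b_{P_j}=\exp(-2^jA_{P_j}\delta)$. ∎

### 4.2. A sequence of counterexamples

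Suppose Proposition 3.2 fails for some $\mathcal G$ and $\varepsilon$. From now on $n$ indexes a sequence: $(K_n,S_n)$ is a counterexample for $N=n$.

Fix a nonprincipal ultrafilter $\omega$; "almost all $n$" refers to $\omega$. Form the algebraically closed field $\mathbf K=\prod_\omega K_n$ and the set $\mathbf S=\prod_\omega S_n\subset\mathcal G(\mathbf K)$.

Let $T$ be the pinned maximal torus of $\mathcal L$, $\Pi$ the set of simple roots, and $\iota$ the opposition involution. For $\beta\in\Pi$, let $\chi_\beta$ be the corresponding fundamental weight multiplied by the index of the root lattice in the weight lattice.

For a dominant character $\chi$, let $\rho_\chi$ be the irreducible representation of $\mathcal L$ with highest weight $\chi$, defined over the algebraic closure of the prime field of $\mathbf K$. Write it in a weight basis that starts with a highest weight vector. By Łoś's theorem it gives a representation of $\mathcal L(K_n)$ with the same weights, for almost all $n$. We use three standard facts.

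- **(R1)** The weight $\chi$ has multiplicity one. Every other weight is $\chi-\sum m_\beta\beta$ with integers $m_\beta\ge0$, and $m_\beta>0$ for some $\beta$ not orthogonal to $\chi$. (Otherwise that weight would be longer than $\chi$.)
- **(R2)** If $\chi$ is $F$-invariant, then $\rho_\chi$ extends to $\mathcal G$. (Send $\sigma\in F$ to the unique intertwiner with the $\sigma$-twist that fixes the highest weight vector.)
- **(R3)** The dimension of $\rho_{j\chi}$ is bounded by a polynomial in $j$.

Put $\chi_*=\sum_{\beta\in\Pi}\chi_\beta$ and $\rho_*=\rho_{\chi_*}$. This representation is injective on $\mathcal G(\mathbf K)$. Indeed, $\mathcal L(\mathbf K)$ is a product of nonabelian simple groups, each of which acts nontrivially. So the kernel meets $\mathcal L(\mathbf K)$ trivially, hence centralizes it, and hence is trivial.

**The set $\Sigma$.** The group $\langle\mathbf S\rangle$ is Zariski dense. To see this, take finitely many equations defining its closure. For almost all $n$ they define a closed subgroup of $\mathcal G(K_n)$ containing $S_n$, and that subgroup must be all of $\mathcal G(K_n)$.

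Apply Lemma 4.1(b) to $\rho_*(S_n\cup\{1\})$. We obtain $\gamma\in\langle\mathbf S\rangle$ and an eigenvalue $z_1=(z_{1,n})$ of $\rho_*(\gamma)$ such that $z_{1,n}$ is $\delta$-large for almost all $n$. In particular $\gamma$ has infinite order.

Consider finite symmetric sets $\Sigma\subset\mathbf S$ such that $\Delta=\langle\Sigma\rangle$ contains $\gamma$ and surjects onto $F$. Choose one maximizing the dimension of the closure of $\Delta$.

The identity component of this closure is nontrivial. By maximality it is normalized by every element of $\mathbf S$, hence by $\mathcal G(\mathbf K)$. Since $F$ is transitive on the simple factors, it equals $\mathcal L(\mathbf K)$. Thus $\Delta$ is Zariski dense. The set $\Sigma$ is represented by symmetric subsets $\Sigma_n\subset S_n$ of constant size.

**Descent.** Let $E$ be the algebraic closure in $\mathbf K$ of the field generated by all eigenvalues of $\rho_*(\Delta)$. We claim that we may assume $\Delta\subset\mathcal G(E)$.

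By Lemma 4.1(a), some conjugate $R\rho_*(\Delta)R^{-1}$ has entries in $E$. For invertible $Y$, the condition
$$YR\rho_*(\Sigma)R^{-1}Y^{-1}\subset\rho_*(\mathcal G(\mathbf K))$$
is a system of equations over $E$. It has the solution $R^{-1}$, so by the Nullstellensatz it has a solution $Y$ over $E$.

By density of $\Delta$, the matrix $YR$ normalizes the closed group $\rho_*(\mathcal G(\mathbf K))$. It therefore induces an abstract automorphism $\phi$ of $\mathcal G(\mathbf K)$. Since $\rho_*$ is an injective algebraic homomorphism defined over $E$, the group $\phi(\Delta)$ is Zariski dense and lies in $\mathcal G(E)$.

By Łoś's theorem, $\phi$ comes from automorphisms $\phi_n$ of $\mathcal G(K_n)$. These preserve $\mathcal L(K_n)$, which is the smallest subgroup of finite index. Applying them changes neither the eigenvalues in $\rho_*$ nor the failure of the conclusion of Proposition 3.2. This proves the claim.

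**The absolute values.** Since $\Delta$ is finitely generated, $E$ has finite transcendence degree. Choose further eigenvalues $z_2,\dots,z_r$ of $\rho_*(\Delta)$ so that $E$ is algebraic over the field generated by $z=(z_1,\dots,z_r)$. Equip $K_n$ with the absolute value $|\cdot|_n$ that Lemma 4.2 gives for $(z_{1,n},\dots,z_{r,n})$.

The elements $y\in\mathbf K$ with $\lim_\omega|y_n|_n<\infty$ form a subring that is integrally closed in $\mathbf K$. It contains every $P(z)$ and, by Lemma 4.2, the inverse of every nonzero $P(z)$. It therefore contains $E$. We have shown:

> **(★)** The formula $|y|=\lim_\omega|y_n|_n$ defines a finite absolute value on $E$. For this absolute value, some eigenvalue of $\rho_*(\Delta)$ has modulus greater than $1$.

Finally, choose measures $\lambda_n$ for which $\Sigma_n$ fails the conclusion of Proposition 3.2 with $N=n$. We will prove that conclusion for almost all $n$ with $N$ independent of $n$. This will be the desired contradiction.

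When $|\cdot|_n$ is archimedean, we enlarge $K_n$ to $\mathbb C$, and enlarge $\mathbf K$ accordingly. This is harmless, because the members of a Schottky family that are carried by a subgroup form a Schottky family for that subgroup.

**Convention.** We now drop the index $n$, and write $G=\mathcal G(K)$ and $L=\mathcal L(K)$. Statements about these groups are asserted for almost all $n$. Constants may depend on the whole sequence and on previously fixed representations and integers, but never on $n$. By (★), any fixed finite set of elements of $E$ has bounded absolute values in $K$.

For a matrix of any shape, $\|P\|$ denotes the sum of the absolute values of its entries. This norm is submultiplicative.

## 5. Growth and anti-concentration

### 5.1. Growth with arbitrary intermediate factors

For an invertible matrix $P$, put $\operatorname{cond}(P)=\|P\|\,\|P^{-1}\|$.

**Lemma 5.1.** *There are a representation $\rho_0=\rho_{j\chi_*}$ of $\mathcal G$, of dimension $D\ge2$, and a constant $C$ with the following property. For $P\in\mathrm{GL}_D(K)$, let $m(P)$ be the largest modulus of an entry of the matrices $P\rho_0(s)P^{-1}$, $s\in\Sigma^2$. Then*
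$$m(P)\ge2,\qquad\operatorname{cond}(P)\le m(P)^C.$$

*Proof.* By (★), after taking a power, there is $a\in\Delta\cap\mathcal L(E)$ such that $\rho_*(a)$ has spectral radius greater than $1$ and $a$ is a product of, say, $q$ elements of $\Sigma^2$. Its semisimple part is conjugate to some $t\in T(E)$ with $|\beta(t)|\ge1$ for all $\beta\in\Pi$. Then $|\chi_*(t)|>1$.

By (R3), we can choose $j$ so that the eigenvalue $\chi_*(t)^j$ of $\rho_0(a)$ has modulus greater than $(2D^2)^q$. This inequality also holds in $K$. But the modulus is at most $\|P\rho_0(a)P^{-1}\|\le(D^2m(P))^q$. Hence $m(P)\ge2$.

The group $\langle\Sigma^2\rangle$ has index at most $2$ in $\Delta$, so it is irreducible in $\rho_0$ over $E$. By Burnside's theorem, each matrix unit $e_{ab}$ is a fixed $E$-linear combination of words in $\rho_0(\Sigma^2)$. Therefore
$$\operatorname{cond}(P)=\sum_{a,b}\|Pe_{ab}P^{-1}\|\le C'm(P)^{C'}\le m(P)^C.\qquad∎$$

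Define the *size* of $g\in G$ by $\ell(g)=\log\operatorname{cond}(\rho_0(g))$. It is subadditive, invariant under inversion, and at least $\log2$. It is bounded on $\Sigma$.

**Lemma 5.2.** *There is $c_0>0$ such that, for every $j\ge1$ and all $g_1,\dots,g_j\in G$, some $s_1,\dots,s_j\in\Sigma$ satisfy*
$$\ell(g_1s_1\cdots g_js_j)\ge c_0\sum_{i=1}^j\ell(g_i).$$

*Proof.* Identify group elements with their images under $\rho_0$. Their determinants have modulus $1$, since $L$ is perfect and $F$ is finite.

Let $R_0$ be the set of rows of the identity matrix, and put $R_i=R_{i-1}g_i\Sigma$. Among $D\times D$ matrices with rows in $R_i$, choose $P_i$ maximizing the modulus of the determinant, and call this maximum $\Phi_i$. Take $P_0=I$. Put $q_i=\Phi_i/\Phi_{i-1}$ and $q_0=1$.

If $P',P''$ have rows in $R_i$ and $P''$ is invertible, Cramer's rule bounds the entries of $P'P''^{-1}$ by $\Phi_i/|\det P''|$.

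Let $Q=P_{i-1}g_i$. For $s\in\Sigma$, the matrix $Qs$ has rows in $R_i$, and $|\det(Qs)|=\Phi_{i-1}$. Applying Cramer's bound to $(Qs)(Qs')^{-1}$ gives $m(Q)\le q_i$. By Lemma 5.1,
$$q_i\ge2,\qquad\operatorname{cond}(Q)\le q_i^C.$$

By Cramer's bound again, the entries of $P_i(Qs)^{-1}$ have modulus at most $q_i$, and those of its inverse have modulus at most $1$. Thus
$$\operatorname{cond}(P_i)\le D^4q_i\operatorname{cond}(Q)\operatorname{cond}(s)\le q_i^{C'}.$$

Since $g_i=P_{i-1}^{-1}Q$, we obtain $\ell(g_i)\le C''\log(q_{i-1}q_i)$. Summing gives $\sum_i\ell(g_i)\le2C''\log\Phi_j$. Finally,
$$\log\Phi_j\le D\max_a\log\|a\|\le D\max_a\ell(a),$$
where $a$ ranges over $g_1\Sigma\cdots g_j\Sigma$. ∎

### 5.2. Cartan projections

Every $a\in L$ has a Cartan decomposition $a=btb'$, with $t\in T(K)$ and $|\beta(t)|\ge1$ for all $\beta\in\Pi$. In the archimedean case, $b,b'$ lie in a fixed maximal compact subgroup of $\mathcal L(\mathbb C)$. In the ultrametric case, they are points of $\mathcal L$ over the valuation ring; see [BT, §7], which allows non-discrete valuations. In both cases $b,b'$ and their inverses are bounded, independently of $n$, in every fixed representation defined over $E$.

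Fix one decomposition for each $a$. Define the dominant vector $\kappa(a)$ by $\chi(\kappa(a))=\log|\chi(t)|$ for all characters $\chi$. For fixed dominant $\chi$,
$$\log\|\rho_\chi(a)\|=\chi(\kappa(a))+O(1).\tag{4}$$

Formula (4) for the weights $\chi_\beta$ determines $\kappa(a)$ up to $O(1)$. Together with submultiplicativity, it gives
$$\kappa(a^{-1})=\iota\kappa(a)+O(1),\qquad\kappa(waw')=\sigma\kappa(a)+O(\ell(w)+\ell(w'))\tag{5}$$
for $\sigma\in F$, $w\in L\sigma$ and $w'\in L\sigma^{-1}$.

Since $\chi_*$ is a positive combination of all the simple roots, and $\ell\ge\log2$, we also have
$$\ell(a)\asymp1+\max_{\beta\in\Pi}\beta(\kappa(a)).\tag{6}$$
In particular, $a^{\pm1}$ has norm at most $e^{O(\ell(a))}$ in every fixed representation defined over $E$.

### 5.3. Anti-concentration

The next lemma is a qualitative version of [BB, Theorem 1.3]. We prove it directly, allowing disconnected groups. The degree of a closed subset of $\mathcal G$ is the sum of the degrees of its irreducible components in the fixed matrix space.

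**Lemma 5.3.** *Given $\eta>0$ and $e\ge1$, the following holds for all large $j$. Let $\Omega\supset E$ be any algebraically closed field. Let $Y\subset\mathcal G(\Omega)$ be closed, with $\deg Y\le e$ and $\dim Y<\dim\mathcal G$. For all $g_0,\dots,g_j\in\mathcal G(\Omega)$ and independent uniform $x_i\in\Sigma$,*
$$\mathbb P(g_0x_1g_1\cdots x_jg_j\in Y)\le\eta.$$

*Proof.* We use induction on $\dim Y$, starting from the empty set. By a union bound we may assume that $Y$ is irreducible.

Let $\mathcal Y$ be the set of left translates of $Y$. The group $\langle\Sigma^2\rangle$ has no finite orbit on $\mathcal Y$. Indeed, the stabilizer of a point in a finite orbit would be a closed subgroup containing $\mathcal L(\Omega)$, contradicting $\dim Y<\dim\mathcal G$.

Put $q=\lceil4/\eta\rceil$ and $\zeta=q^{-2}$. Split the product in the middle as $uu'$.

We first show that, for large $j$, every value of $u^{-1}Y$ has probability at most $\zeta$. Its law is obtained from a point mass by translations and by the averaging operation $\psi\mapsto\psi'=|\Sigma|^{-1}\sum_ss\psi$. Neither operation increases $\|\psi\|_\infty$ or $\|\psi\|_2$, and
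$$\|\psi\|_2^2-\|\psi'\|_2^2=\frac1{2|\Sigma|^2}\sum_{s,s'\in\Sigma}\|s\psi-s'\psi\|_2^2.$$

Suppose $\psi>\zeta$ at some point. In the Schreier graph of $\Sigma^2$, the ball of radius $2q^2$ about that point has more than $2/\zeta$ vertices. So it contains a vertex where $\psi<\zeta/2$, and along some edge $\psi$ changes by at least $\zeta^2/4$. The averaging then lowers $\|\psi\|_2^2$ by at least $\zeta^4/(32|\Sigma|^2)$. This can happen only a bounded number of times, which proves the assertion.

By induction and Bézout's inequality, for large $j$ we have $\mathbb P(u'\in Y'\cap Y'')\le\zeta$ for all distinct $Y',Y''\in\mathcal Y$. Hence fewer than $q$ translates $Y'$ satisfy $\mathbb P(u'\in Y')>\eta/2$. Otherwise the union of $q$ of them would have probability at least $q\eta/2-q^2\zeta/2>1$.

It follows that $\mathbb P(u'\in u^{-1}Y)\le q\zeta+\eta/2\le\eta$. ∎

We now bring in the measure $\lambda$, using a quantile in place of a moment. Put $p=1/(4|F|)$, and let $h=h_n$ be the least number with $\lambda(\ell\le h)\ge1-p$. Then $h\ge\log2$, and $h$ may be unbounded in $n$.

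Call $g$ *tame* if $g\in L$ and $\ell(g)\le h$. We have
$$\lambda(\ell\ge h)\ge p,\qquad\lambda(\text{tame elements})\ge p.\tag{7}$$

For even $j$, a *connector of length $j$* is a random element $g_0x_1g_1\cdots x_jg_j$, with fixed tame $g_i$ and independent uniform $x_i\in\Sigma$, conditioned to lie in $L$. By (3), the conditioning event has probability at least $1/|F|$. The inverse of a connector is a connector. For fixed $j$, the values of a connector have size $O(h)$.

**Lemma 5.4.** *Fix a dominant $\chi$ and $\eta>0$. For every sufficiently large even $j$ there is $C$ such that*
$$\mathbb P\big(|f\rho_\chi(u)v|<e^{-Ch}\|f\|\,\|v\|\big)\le\eta$$
*for every connector $u$ of length $j$, every nonzero row $f$ and every nonzero column $v$.*

*Proof.* Over any algebraically closed extension of $E$, irreducibility shows that the sets $\{a\in\mathcal L:f\rho_\chi(a)v=0\}$, with $f,v\ne0$, are proper closed subsets of $\mathcal L$. Their degrees are bounded. Take $j$ large enough for Lemma 5.3, with this degree bound and with $\eta/|F|$ in place of $\eta$.

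Suppose that no $C$ works. Then there are counterexamples $(g_{i,n}),f_n,v_n$ with constants $C_n$ tending to infinity along $\omega$. Scale $f_n$ and $v_n$ so that each has an entry of maximal modulus equal to $1$.

Consider the valuation ring
$$\mathcal O=\{y\in\mathbf K:\ \text{for some }C,\ |y_n|_n\le e^{Ch_n}\text{ for almost all }n\}.$$
It contains $E$, so $E$ embeds in the algebraic closure $\Omega$ of its residue field. The tame sequences $(g_{i,n})_n$ define points of $\mathcal L(\mathcal O)$. The vectors $f,v$ have nonzero reductions $\bar f,\bar v$.

The set of tuples $(x_1,\dots,x_j)$ for which the product lies in $L$ and the coefficient is too small is the same for almost all $n$. Its density in $\Sigma^j$ exceeds $\eta/|F|$. For each such tuple, $f\rho_\chi(u)v$ lies in the maximal ideal of $\mathcal O$, so $\bar f\rho_\chi(\bar u)\bar v=0$. This contradicts Lemma 5.3 over $\Omega$. ∎

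## 6. Proof of Proposition 3.2

Let $Z_j=x_0g_1x_1\cdots g_jx_j$, where the $g_i$ have law $\lambda$ and the $x_i$ are uniform on $\Sigma$, all independent. Call a set $W\subset G$, depending on $n$, *attainable* if there are $j$ and $c_1>0$, independent of $n$, such that $\mathbb P(Z_j\in W)\ge c_1$ for almost all $n$.

We use three observations.

- If $W$ is attainable, so is $W^{-1}$, because $\lambda$ and $\Sigma$ are symmetric.
- If a finite union is attainable, so is one of its members, because $\omega$ is an ultrafilter.
- We may extend a word $Z_j$, or join two such words, by a bounded number of new letters. Requiring the new $g_i$ to be tame, and prescribing the new $x_i$ as functions of all the other letters, costs only a constant factor in probability, by (7).

### Step 1: one large gap

For $\beta\in\Pi$, put
$$W_\beta(C)=\{a\in L:\beta(\kappa(a))\ge Ch\}.$$
Let $\Theta$ be the set of $\beta$ such that $W_\beta(C)$ is attainable for every $C$. We claim that $\Theta\ne\varnothing$.

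By (7) and Lemma 5.2, we have $\ell(Z_j)\ge c_0jh-O(1)$ with probability at least $(p/|\Sigma|)^j$. A fraction at least $1/|F|$ of this probability lies in a single coset of $L$. Appending at most $|F|$ pairs $gx$, with $g$ tame and $x\in\Sigma$ prescribed, moves that coset into $L$. This changes the size by $O(h)$, with a constant independent of $j$.

Hence $\{a\in L:\ell(a)\ge Ch\}$ is attainable for every $C$. By (6), for every $C$ some $W_\beta(C)$ is attainable. Since $\Pi$ is finite, the claim follows.

The set $\Theta$ is $\iota$-invariant, by inversion and (5). It is also $F$-invariant. To see this, apply (5) to $sgag's^{-1}$, with $g,g'$ tame and $s\in\Sigma$, and recall that the image of $\Sigma$ generates $F$.

### Step 2: simultaneous gaps

Apply Lemma 5.4 to all the $\chi_\beta$, with a common length and with $\eta<1/|\Pi|$. Given $a,a'\in L$, take for $f$ a row of $\rho_{\chi_\beta}(a)$ of largest norm, and for $v$ a column of $\rho_{\chi_\beta}(a')$ of largest norm. By a union bound, every connector of that length has a value $u$ such that
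$$\|\rho_{\chi_\beta}(aua')\|\ge e^{-O(h)}\|\rho_{\chi_\beta}(a)\|\,\|\rho_{\chi_\beta}(a')\|\qquad\text{for all }\beta\in\Pi.$$
Submultiplicativity gives the opposite inequality with $e^{O(h)}$. By (4),
$$\kappa(aua')=\kappa(a)+\kappa(a')+O(h),$$
uniformly in $a$ and $a'$.

Cartan projections are dominant, so $aua'$ keeps every gap of $a$ and of $a'$, up to $O(h)$. By induction, $\bigcap_{\beta\in\Theta}W_\beta(C)$ is attainable for every $C$. Since $\iota\Theta=\Theta$, (5) shows that the symmetric set
$$W(C)=\{a\in L:\ \beta(\kappa(a))\ge Ch\text{ and }\beta(\kappa(a^{-1}))\ge Ch\text{ for all }\beta\in\Theta\}$$
is also attainable for every $C$.

### Step 3: the Schottky family

Put $\chi=\sum_{\beta\in\Theta}\chi_\beta$ and $\rho=\rho_\chi$. By (R2), $\rho$ extends to $G$. Its dimension is at least $2$. Let $G$ act through $\rho$ on the set $X$ of nonzero column vectors. Fix an even length $j$ given by Lemma 5.4 for $\chi$ and $\eta=\varepsilon/2$.

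Let $u,u'$ be independent connectors of length $j$. Let $b,b'$ be bounded factors of any Cartan decompositions, and let $w\in G$ be arbitrary. The matrix $Q=\rho(b'u'wub)$ has top left entry
$$Q_{11}=f\rho(u')\rho(w)\rho(u)v,$$
where $f$ is the first row of $\rho(b')$ and $v$ is the first column of $\rho(b)$. The norms of $f$ and $v$ are bounded below.

Apply Lemma 5.4 to $u$, using a row of $\rho(w)$ of largest norm. With probability at least $1-\varepsilon/2$,
$$\|\rho(w)\rho(u)v\|\ge e^{-O(h)}\|\rho(w)\|.$$
Then condition on $u$ and apply the lemma to $u'$. Since $\|Q\|\le e^{O(h)}\|\rho(w)\|$, we obtain
$$\mathbb P\big(|Q_{11}|\ge r\|Q\|\big)\ge1-\varepsilon,\qquad r=e^{-C_1h},\tag{8}$$
where $C_1>0$ does not depend on $b,b',w$ or the connectors.

Define
$$A_0=\Big\{\xi\in X:\sum_{i\ge2}|\xi_i|\le\tfrac r2|\xi_1|\Big\},\qquad B_0=\big\{\xi\in X:|\xi_1|\ge\tfrac r4\|\xi\|\big\}.$$
On the event in (8), $QA_0\subset B_0$. Indeed, if $\xi\in A_0$ and $\xi_1=1$, then $|(Q\xi)_1|\ge\frac r2\|Q\|$ and $\|Q\xi\|\le2\|Q\|$.

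Take $C=2C_1+4$, so that $e^{-Ch}\le r^2/16$. Let $a\in W(C)$ have Cartan decomposition $btb'$. By (R1), every diagonal entry of $\rho(t)$ after the first has modulus at most $r^2/16$ times that of the first. Thus $\rho(t)$ maps the set $\{\xi\in X:|\xi_1|\ge\frac r8\|\xi\|\}$ into $A_0$. This set strictly contains $B_0$, because $|K^\times|$ is dense in $\mathbb R_{>0}$. Therefore
$$\rho(t)B_0\subsetneq A_0.$$

For independent connectors $u,u'$ of length $j$, mark the element $y=uau'$ by
$$A(y)=\rho(ub)A_0,\qquad B(y)=\rho(b'u')^{-1}B_0.$$
Then $yB(y)\subsetneq A(y)$. Define $A(y^{-1})$ and $B(y^{-1})$ by the same rule, applied to $y^{-1}=u'^{-1}a^{-1}u^{-1}$.

Let $\mathcal F$ be the set of all laws obtained in this way, as $a\in W(C)$ and the connectors vary. It is closed under inversion. Take independent $y_i=u_ia_iu_i'$ of this form, with $a_i=b_it_ib_i'$ for $i=1,2$. The inclusion $wA(y_2)\subset B(y_1)$ says exactly that
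$$\rho(b_1'u_1'wu_2b_2)A_0\subset B_0.$$
By (8), this has probability at least $1-\varepsilon$. So $\mathcal F$ is an $\varepsilon$-Schottky family.

### Step 4: conclusion

By Step 2, there are $j'$ and $c_1>0$ with $\mathbb P(Z_{j'}\in W(C))\ge c_1$. Consider the word
$$(g\,x\,g\cdots x\,g)\;Z_{j'}\;(g\,x\,g\cdots x\,g),$$
in which all letters are independent and each outer factor has $j$ letters $x$. It has the form (2), with $2j+j'+1$ letters $x$.

With probability at least $c_1p^{2j+2}$, the letters $g$ have the following two properties:

- those in the outer factors are tame;
- for those in the middle factor, some choice of the middle letters $x$ gives a value $a\in W(C)$.

Fix such letters $g$. Require the middle letters $x$ to take these values, and require both outer factors to lie in $L$. This event has conditional probability at least $|\Sigma|^{-j'-1}|F|^{-2}$. Given this event, the word is $uau'$ with $u,u'$ independent connectors, so its law belongs to $\mathcal F$.

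The length of the word and both probability bounds are independent of $n$. Hence the conclusion of Proposition 3.2 holds for $(\Sigma_n,\lambda_n)$, for almost all $n$, with a single value of $N$. This contradicts the choice of $\lambda_n$. Proposition 3.2 follows, and with it Theorems A, B and C. ∎
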